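\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Prob{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\dist{\mathrm{dist}}
\def\Up{\mathrm{Up}}
\newcommand{\op}[1]{\ensuremath{\mathsf{#1}}}

\newtheorem{Def}{Definition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Claim}[Def]{Claim}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\noindent
{\LARGE \bf Failure of the Masur--Veech theorem for rectangle exchanges}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\small By the theorem of Masur and Veech, which settled Keane's conjecture, minimal interval exchanges are uniquely ergodic outside a null set of parameters. Here, the corresponding statement for rectangle exchanges is shown to be false. For some integer $\nu$, we construct a non-empty open subset of the space of all exchanges of $\nu$ rectangles of the square in which almost every map is minimal and not ergodic. This set is parametrised by two lengths, and the conclusion holds whenever both are irrational. Moreover, these maps have uncountably many ergodic invariant measures, none of them absolutely continuous, so the finiteness theorem for minimal interval exchanges fails as well. The maps are obtained from a finite automaton which reads two Sturmian sequences and simulates itself at every scale, whatever their slopes.}
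\end{abstract}

\section{Introduction}
An {\em interval exchange} cuts an interval into finitely many pieces and rearranges them by translations. For these maps, the relation between density and equidistribution of orbits is well understood. An irreducible exchange with rationally independent lengths is minimal \cite{K75}, and a minimal exchange has finitely many ergodic invariant probability measures \cite{Ka73,V78}. It may have more than one \cite{KN76,K77}. However, Keane conjectured, and Masur \cite{M82} and Veech \cite{V82} proved, that for every irreducible permutation this only happens for a null set of lengths.

Rectangle exchanges, introduced by Haller \cite{H81}, are the most direct two-dimensional analogue. The Masur--Veech theorem has led to the conjecture that most piecewise isometries are uniquely ergodic on their attractors; see \cite{T16} for an informal statement. Minimality cannot be dropped from such a statement: in the family of rectangle exchanges studied by W.~P.~Hooper \cite{H13}, almost every point is periodic for almost every parameter. What remains of Keane's conjecture is the following question. In each combinatorial type of rectangle exchanges, do the maps that are minimal but not uniquely ergodic form a null set? Failing this, does a minimal rectangle exchange at least have finitely many ergodic measures?

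Few general results bear on these questions. Rectangle exchanges have zero entropy \cite{GH97,B01}, and a sufficient condition for minimality is given in \cite{H81}. The minimal examples obtained from cut-and-project sets in \cite{AKY21} have equidistributed orbits. Minimal non-ergodic examples can be obtained as products of interval exchanges, but those inherited from a non-ergodic factor are exceptional among products. The side lengths of a rectangle exchange obey linear constraints, and one might look there for an obstruction. In dimension one, however, unique ergodicity remains typical under a large class of such constraints \cite{DS17}, and {\em every} minimal exchange whose lengths span a rational space of dimension two is uniquely ergodic \cite{B88}. To our knowledge, both questions have remained open.

We answer both in the negative. To every finite automaton that moves two heads along the codings of two rotations, we associate a two-parameter family of rectangle exchanges (Section \ref{S-SET}). Near each point with irrational parameters, this family contains {\em all} exchanges with the same number of rectangles. We then construct an automaton for which each such point is a minimal map with a measurable invariant function whose level sets all have zero area (Theorem \ref{MAIN} in Section \ref{S-MAIN}). No Diophantine condition is required.

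The construction (Section \ref{S-DETAILS}) combines several known ideas. Self-simulation is taken from G\'acs \cite{G86} and from Durand, Romashchenko and Shen \cite{DRS12}, and the control of a machine started in an arbitrary configuration goes back to P.~K.~Hooper \cite{H66}. The automaton is made invertible by walking around its trees of configurations, as in \cite{S80,LMT00}. The invariant function results from modifications on sets of summable measure, as in Veech's skew products \cite{V69}. Rectangle exchanges driven by two rotation codings, and their renormalisation, appear in \cite{H13}. The main new ingredient is a way to locate widely spaced markers in every Sturmian sequence, using far fewer states than their spacing (Lemma \ref{MARK}). The scope of the result is discussed in Section \ref{S-DISC}, and three lemmas are proved in the appendices.

\section{Rectangle exchanges associated with automata}\label{S-SET}
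All rectangles are of the form $[a,b)\times[c,d)$ with $a<b$ and $c<d$. An {\bf exchange of $\nu$ rectangles} is given by two partitions $(R_i)_{i=1}^\nu$ and $(R'_i)_{i=1}^\nu$ of $[0,1)^2$ into rectangles, where $R'_i$ is a translate of $R_i$. The map translates each $R_i$ onto $R'_i$. It is {\bf minimal} if every forward orbit is dense. Recording the sizes and positions of the rectangles identifies the set $\cE_\nu$ of all these exchanges with a subset of $\R^{6\nu}$. Fixing the relative order of the vertical sides and of the horizontal sides in each partition decomposes $\cE_\nu$ into finitely many relatively open convex polytopes. They replace the simplices of lengths attached to permutations in dimension one.

Given $\alpha,\beta\in(0,1)$ and $(x,y)\in[0,1)^2$, define $u\in\{1,2\}^\Z$ by
\[
u_i=1\quad\text{iff}\quad x+i\alpha\ \text{mod}\ 1\in[0,1-\alpha),
\]
and define $v$ likewise from $y$ and $\beta$. We regard integers as {\bf cuts}, the letter $u_i$ lying between the cuts $i$ and $i+1$.

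An {\bf automaton} has a finite set $\Sigma$ of states and two heads, $X$ on a cut of $u$ and $Y$ on a cut of $v$. Each state prescribes one of two things: a change of state, or the move of one head across one letter, followed by a change of state that depends on this letter. The new state must differ from the old one. This defines a map $P$, in general not invertible, of the set $\cC_0=\Sigma\times\Z^2$ of configurations.

Join each $c\in\cC_0$ to $Pc$ by an edge. The {\bf type} of this edge is the state of $c$, together with the letter crossed if a head moves. Number the types by the elements of $\Z_J=\Z/J\Z$. Distinct edges of type $i$ have no common end point, so there is an involution $\tau_i$ that swaps the ends of each of them and fixes all other configurations.
\begin{Def}
The {\bf contour map} is the bijection of $\Z_J\times\cC_0$ given by $F(i,c)=(i+1,\tau_ic)$.
\end{Def}
An orbit of $F$ which reaches a vertex through some edge leaves it through the next edge at this vertex, in the cyclic order of types. Write $\Up(b)=\bigcup_{t\geq0}P^{-t}\{b\}$.
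\begin{Claim}\label{TOUR}
Assume that $P$ has no periodic point. Then $F$ has none either. If $\Up(b)$ is finite, then $\Z_J\times\Up(b)$ is a segment of a single orbit of $F$, which enters and leaves it through the edge $\{b,Pb\}$.
\end{Claim}
\noindent{\sl Proof.} The graph is a forest with infinite components. A closed walk in a tree that leaves a vertex through an edge comes back through the same edge. Hence a periodic orbit would use every edge at every vertex that it visits, and would cover a component. The second assertion follows by induction on the size of $\Up(b)$. \hfill$\Box$
\medskip

The {\bf projection} of $(\sigma,p,q)\in\cC_0$ is the point $(\sigma,x+p\alpha,y+q\beta)$ of $\Sigma\times[0,1)^2$, coordinates being taken mod 1. Under projection, $\tau_i$ becomes a map independent of $(x,y)$, which swaps two squares, or two strips of different squares, by translation. For instance, a forward move of $X$ across the letter 1 swaps $\{\sigma\}\times[0,1-\alpha)\times[0,1)$ with $\{\sigma'\}\times[\alpha,1)\times[0,1)$.

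Therefore $F$ projects to a bijection $F_{\alpha,\beta}$ of $\Z_J\times\Sigma\times[0,1)^2$. Both in its source and in its target, each unit square is cut into four {\bf cells}, with widths $\alpha,1-\alpha$ and heights $\beta,1-\beta$, and source cells are translated onto target cells. By a {\bf tower} over $F_{\alpha,\beta}$, we mean a map that translates each source cell through finitely many additional copies of itself before sending it to its target.
\begin{Lem}\label{RIGID}
For every automaton, there are an integer $\nu$ and an injective affine map $(\alpha,\beta)\mapsto T_{\alpha,\beta}$ from $(0,1)^2$ to $\cE_\nu$ such that $T_{\alpha,\beta}$ is, up to scaling, a tower over $F_{\alpha,\beta}$. If $\alpha$ and $\beta$ are irrational, then the image of this affine map contains a neighbourhood of $T_{\alpha,\beta}$ in $\cE_\nu$.
\end{Lem}
The proof is given in Appendix \ref{A-RIGID}.

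\section{Minimality without ergodicity}
\subsection{Main result and principles of the construction}\label{S-MAIN}
\begin{Thm}\label{MAIN}
There is an automaton, with a numbering of its edge types, such that for all irrational $\alpha,\beta\in(0,1)$,
\begin{itemize}
\item[(i)] $T_{\alpha,\beta}$ has a measurable invariant function, defined almost everywhere, all of whose level sets have zero area;
\item[(ii)] $T_{\alpha,\beta}$ is minimal.
\end{itemize}
\end{Thm}
An invariant function is almost surely constant for every ergodic measure. Thus (i) excludes absolutely continuous ergodic measures, and the ergodic decomposition of area has no atom. Together with Lemma \ref{RIGID}, this gives the following statement.
\begin{Cor}
For some $\nu$, the space $\cE_\nu$ has an open subset, affinely isomorphic to an open square, in which every map outside countably many line segments is minimal and has uncountably many ergodic invariant probability measures, none of which is absolutely continuous.
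\end{Cor}

The automaton groups the letters of $u$ and $v$ into long tiles, which again form Sturmian sequences, and it simulates a copy of itself that reads these tiles. The state of the copy is stored partly in the position of a head inside its tile. There is room left in this position for two more bits. The $n$th copy therefore has a memory made of two words of length $n$, the {\em key} and the {\em data}.

The key can be overwritten freely, but the data can be overwritten only when the key is zero. Every configuration eventually reaches a configuration of the $n$th copy, for every $n$. Almost surely, the key is then non-zero for all large $n$, so the data converge. Their limit is the invariant function. On the other hand, suitable positions of the heads lead from any local pattern to any prescribed configuration of a high enough level. This yields minimality.

Both assertions of the theorem pass to towers, so it suffices to prove them for $F_{\alpha,\beta}$. From now on, $\alpha$ and $\beta$ are irrational.

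\subsection{Details of the construction}\label{S-DETAILS}
\subsubsection{Markers in Sturmian sequences}
A {\bf Sturmian subshift} is the closure of the set of codings of an irrational rotation, as above, up to renaming the two letters. Its elements are Sturmian sequences. We identify $\{0,1,2,3\}$ with the group $(\Z/2\Z)^2$ by binary expansion, and we allow the two letters to be any two elements of $\{1,2,3\}$.

A set $Z$ of cuts, unbounded in both directions, divides $\Z$ into {\bf tiles} $[p,p')$, where $p<p'$ are consecutive in $Z$. This tile carries the word $u_p\cdots u_{p'-1}$. Define a pseudo-distance by $\dist_Z(p,q)=\#(Z\cap(p,q])$ for $p\leq q$.

A {\bf reader} is a finite automaton with one head, an initial state, and two halting states, which accept and reject. It {\bf tests} $Z$ if, when started in its initial state at any cut $p$, it halts at $p$, and accepts iff $p\in Z$. It is {\bf $K$-confined} by $Z$ if, when started in {\em any} state at any cut $p$, it halts, and only visits cuts $q$ with $\dist_Z(p,q)\leq K$.
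\begin{Lem}\label{MARK}
For every $L>0$, there are positive integers $S,K,N$ with $N\geq L(S+K)$, and a reader with $S$ states, such that the following holds. In every Sturmian sequence $u$ on two letters of $\{1,2,3\}$, the reader tests a set $Z(u)$ and is $K$-confined by it. Moreover,
\begin{itemize}
\item[(i)] the tiles of $Z(u)$ carry exactly two words. Both have length at least $N$ and contain each letter of $u$ at least twice. Each letter occurs in either word at most twice as often as in the other;
\item[(ii)] labelling each tile by the sum of its letters in $(\Z/2\Z)^2$ gives a Sturmian sequence $\mathcal Ru$ on two letters of $\{1,2,3\}$.
\end{itemize}
The two words, and the subshift of $\mathcal Ru$, depend only on the subshift of $u$.
\end{Lem}
The proof is given in Appendix \ref{A-MARK}. Iterating $\mathcal R$ produces sets of cuts
\[
\Z=Z^0(u)\supset Z^1(u)\supset Z^2(u)\supset\cdots.
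\]
The tiles of $Z^n$ are called {\bf $n$-tiles}, and their labels form the sequence $\mathcal R^nu$. For fixed $\alpha$, the label of an $n$-tile determines its word and its subdivision at all lower levels. By (i), the lengths of any two $n$-tiles of $u$ differ by a factor at most 2. The {\bf offset} of an $n$-tile, or of its left end, is the number of $n$-tiles that precede it in its $(n+1)$-tile.

\subsubsection{A program that simulates itself}
A {\bf program} is a finite set $W$ of {\bf lines}. Each line $w$ carries one of the 22 operations listed below, and has a successor $\mathrm{next}(w,a)\neq w$ for each answer $a\in\{0,1,2,3\}$. There is a distinguished line $w_0$. Let $m=4\,\#W$ and fix a bijection
\[
(w,k,d)\mapsto\langle w,k,d\rangle\quad\text{from}\quad W\times\{0,1\}^2\quad\text{to}\quad\{0,\dots,m-1\},
\]
such that $\langle w_0,1,d\rangle=d$.

An {\bf $n$-configuration} consists of a line, a {\bf register} $r\in\{0,\dots,m-1\}$, a {\bf key} $\kappa\in\{0,1\}^n$, {\bf data} $\delta\in\{0,1\}^n$, and head positions $p\in Z^n(u)$ and $q\in Z^n(v)$. Key and data form the {\bf memory}. Let $\cC_n$ be the set of $n$-configurations. The map $P_n:\cC_n\to\cC_n$ executes the operation of the current line and passes to the successor given by its answer. The answer is 0 unless stated otherwise.
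\begin{itemize}
\item Four {\em moves} take $X$ or $Y$ forward or backward across one $n$-tile. The answer is the label of this tile.
\item \op{Idle} does nothing. \op{Zero} and \op{One} set $r$ to 0 and to 1. \op{Inc} and \op{Dec} add $\pm1$ to $r$ mod $m$, and answer 1 when $r$ wraps around.
\item $\op{Key}_b$, for $b\in\{0,1\}$, appends $b$ to $\kappa$ and then deletes the first bit.
\item $\op{Data}_b$, for $b\in\{0,1\}$, does the same to $\delta$ and answers 1, provided that $\kappa$ contains no 1. Otherwise it does nothing.
\item $\op{Ask}_1,\dots,\op{Ask}_5$ and $\op{Upd}_0,\dots,\op{Upd}_3$ consult the program, as follows.
\end{itemize}
To execute a line $w$ on a memory $(\kappa k,\delta d)$ of length $n+1$ amounts to executing an operation $\omega(w,k,d)$ on $(\kappa,\delta)$, with the same answer $a$, and then replacing the last bits $(k,d)$ by $(k',d')$. These are given by the table below.
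\begin{center}
\begin{tabular}{|l|l|l|}
\hline
operation of $w$&$\omega(w,k,d)$&$(k',d')$\\
\hline
$\op{Key}_b$&$\op{Key}_k$&$(b,d)$\\
$\op{Data}_b$, when $k=0$&$\op{Data}_d$&$(0,b)$ if $a=1$, else $(0,d)$\\
$\op{Data}_b$, when $k=1$&\op{Idle}&$(1,d)$\\
any other&the same operation&$(k,d)$\\
\hline
\end{tabular}
\end{center}
Number the operations with five bits. When $r=\langle w,k,d\rangle$, the operation $\op{Ask}_i$ answers the $i$th bit of the number of $\omega(w,k,d)$, and $\op{Upd}_a$ replaces $r$ by $\langle\mathrm{next}(w,a),k',d'\rangle$. There is no circularity here. A program only mentions the names of operations, and their meaning is fixed once it has been written.

We embed $\cC_{n+1}$ in $\cC_n$ by
\begin{equation}\label{EMBED}
(w,r,\kappa k,\delta d,p,q)\mapsto(w_0,r,\kappa,\delta,p,q'),
\end{equation}
where $q'$ lies $\langle w,k,d\rangle$ tiles of level $n$ after $q$. When $m\leq N$, this identifies $\cC_{n+1}$ with the set of $n$-configurations whose line is $w_0$, whose $X$-offset is 0 and whose $Y$-offset is less than $m$. Thus $\cC_0\supset\cC_1\supset\cdots$. When we speak of the line, register, memory or heads of an element of $\cC_n$, we mean those of level $n$.
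\begin{Lem}\label{PROG}
There is an absolute constant $C_0\in\N$ such that every reader of Lemma \ref{MARK} yields a program with $\#W\leq C_0S$ and the following properties. It has lines $w_1$ and $w_2$ carrying \op{One} and \op{Zero}. The only line leading to $w_2$ is $w_1$, and $w_2$ has a single successor, to which no other line leads. For each operation $\omega$ other than a move, there is a line $e_\omega$ that carries $\omega$ and leads to $w_0$. Moreover, if $m\leq N$, then for every $n$:
\begin{itemize}
\item[(a)] $P_{n+1}$ is the first return map of $P_n$ to $\cC_{n+1}$. Between two visits to $\cC_{n+1}$, the orbit passes through line $w_2$ with register 1.
\item[(b)] Let the line of $c\in\cC_{n+1}$ carry \op{Zero}. Before its return, the orbit of $c$ passes through an $n$-configuration whose line carries \op{Zero}, whose register equals that of $c$, and whose other components do not depend on this register.
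\item[(c)] The $P_n$-orbit of every $c\in\cC_n$ has a first point $\pi_n(c)$ in $\cC_{n+1}$, possibly $c$ itself. Until then, at most one \op{Key} or \op{Data} operation is executed, and each head stays within $Z^{n+1}$-distance $C_0K$ of its initial position.
\item[(d)] If $c$ has line $w_0$ and $X$-offset $i>0$, then $\pi_n(c)$ has line $w_0$, last key bit 1 and last data bit $i$ mod 2. Its heads are at the left ends of the $(n+1)$-tiles that contain the heads of $c$.
\item[(e)] If both offsets of $c$ are at least $m$, then $\pi_n(c)$ has line $w_0$ and last key bit 1.
\end{itemize}
\end{Lem}
The program and the proof are given in Appendix \ref{A-PROG}. We now fix the reader given by Lemma \ref{MARK} for $L=256\,C_0$. With $D=C_0K+1$, we then have
\begin{equation}\label{BIGN}
N\geq64(m+D).
\end{equation}
At level 0 the memory is empty, so $P=P_0$ is an automaton with $\Sigma=W\times\{0,\dots,m-1\}$. We number its edge types lexicographically, by line, then register, then letter. This is the automaton of Theorem \ref{MAIN}. It does not depend on $(\alpha,\beta)$.

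For $c\in\cC_0$, let $c_0=c$ and $c_{n+1}=\pi_n(c_n)$, so that $c_n$ is the first point of the $P$-orbit of $c$ in $\cC_n$. The passage from $c_n$ to $c_{n+1}$ is called {\bf stage $n$}. Lemma \ref{PROG} has three immediate consequences.
\begin{itemize}
\item $P$ has no periodic point. Indeed, every orbit meets every $\cC_n$, and return times to $\cC_n$ are at least $2^n$.
\item For each $n$, entrance and return times to $\cC_n$ are bounded. Indeed, the path in (c) has no repetition and stays in a set of bounded size.
\item The heads of $c_n$ are within $Z^n$-distance $D$ of those of $c$. This follows by induction, since $\dist_{Z^n}\leq D\leq N$ implies $\dist_{Z^{n+1}}\leq1$.
\end{itemize}

\subsubsection{The invariant function}\label{S-INV}
Say that level $n$ is {\bf deep} for $c\in\cC_0$ if, for each head, at least $m+D$ tiles of level $n$ separate the $n$-tile containing this head from either end of its $(n+1)$-tile. In this case, the heads of $c_n$ lie in the same $(n+1)$-tiles as those of $c$, and their offsets are at least $m$. Items (d) and (e) then give the following statement.
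\begin{Claim}\label{DEEP}
If level $n$ is deep, then $c_{n+1}$ has line $w_0$ and last key bit 1. If level $n-1$ is deep too, then the heads of $c_{n+1}$ are at the left ends of the $(n+1)$-tiles containing the heads of $c$. If level $n-2$ is deep as well, then the last data bit of $c_{n+1}$ is $i_n$ mod 2, where $i_n$ is the offset of the $n$-tile containing the head $X$ of $c$.
\end{Claim}

\noindent{\sl Proof of Theorem \ref{MAIN} (i).} All constructions commute with shifts of $u$ and $v$. Hence the data $\delta(c_n)$ depend only on the projection of $c$, and they do so measurably. Fix $\sigma\in\Sigma$, let $c=(\sigma,0,0)$, and let $(x,y)$ be uniformly distributed.

Let $p_n,q_n\leq0$ be the left ends of the $n$-tiles of $u$ and $v$ that contain 0, and let $\cF_n$ be the $\sigma$-algebra generated by $(x+p_n\alpha,y+q_n\beta)$ mod 1. Then $\cF_{n+1}\subset\cF_n$. Since translations preserve area, conditionally on $\cF_{n+1}$ the origin is uniformly distributed in the product of its two $(n+1)$-tiles. The event $G_n$ that level $n$ is deep, and the offset $i_n$, are $\cF_n$-measurable. An $(n+1)$-tile consists of at least $N$ tiles of level $n$, whose lengths differ by a factor at most 2. So \eqref{BIGN} gives
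\begin{equation}\label{COND}
\Prob(G_n^c\,|\,\cF_{n+1})\leq\frac{8(m+D)}N\leq\frac18,\qquad
\Prob(i_n\equiv b\ \text{mod}\ 2\,|\,\cF_{n+1})\geq\frac{N-1}{3N+1}\geq\frac14
\end{equation}
for $b\in\{0,1\}$.

By (c), each stage applies at most one \op{Key} or \op{Data} operation, and then appends one bit to the key and one to the data. If level $j$ is deep, the key of $c_{j+1}$ has a 1 in position $j+1$. Each later stage lowers this position by at most one. Hence the key of $c_n$ contains a 1 for $j+1\leq n\leq2j+1$. It follows that stage $n$ can modify the existing data only if no level $j\in[n/2,n-1]$ is deep. By \eqref{COND}, this has probability at most $8^{-\lfloor n/2\rfloor}$. By the Borel--Cantelli lemma, almost surely $\delta(c_n)$ is a prefix of $\delta(c_{n+1})$ for all large $n$. Therefore
\[
\Phi(c)=\lim_{n\to\infty}\delta(c_n)\in\{0,1\}^\N
\]
exists almost surely.

Fix $\xi\in\{0,1\}^\N$, and consider the event
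\[
H_n=G_{n-2}\cap G_{n-1}\cap G_n\cap\{i_n\not\equiv\xi_{n+1}\ \text{mod}\ 2\}\in\cF_{n-2}.
\]
By \eqref{COND}, we have $\Prob(H_n\,|\,\cF_{n+1})\geq\eta:=(\frac78)^2\cdot\frac18$. Successive conditioning shows that $M$ consecutive events of the sequence $(H_{3l})_l$ all fail with probability at most $(1-\eta)^M$. So infinitely many $H_n$ occur, almost surely. By Claim \ref{DEEP}, on $H_n$ the last bit of $\delta(c_{n+1})$ differs from $\xi_{n+1}$. Hence $\Prob(\Phi(c)=\xi)=0$.

Finally, if some level $j$ is deep, then $c\notin\cC_{j+1}$, and so $(Pc)_n=c_n$ for all $n>j$. Thus $\Phi(Pc)=\Phi(c)$ almost surely. Since $\cC_0$ is countable, for almost every $(x,y)$ the function $\Phi$ takes equal values at the two ends of every edge. Consequently $(i,c)\mapsto\Phi(c)$ defines an $F_{\alpha,\beta}$-invariant function whose level sets are null. \hfill$\Box$

\subsubsection{Minimality}
We first show that every configuration of a high level can be reached from every open set.
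\begin{Lem}\label{STEER}
For every non-empty open set $U\subset\Sigma\times(0,1)^2$, there is $n$ with the following property. For every $(x,y)$ and every $c'\in\cC_n$, some $c\in\Up(c')$ projects into $U$.
\end{Lem}
\noindent{\sl Proof.} By Section \ref{S-INV}, some configuration $c^*$ that projects into $U$ has infinitely many pairs of consecutive deep levels $j-1,j$. For such a pair, call $c$ a {\em copy} of $c^*$ if it has the same state, and its heads occupy the same places in $(j+1)$-tiles with the same labels. Copies may lie over any $(x,y)$. Levels $j-1$ and $j$ are deep for every copy. Moreover, a copy sees the same letters as $c^*$ up to distance $N^j$ from each head. Cylinders of a rotation coding are intervals whose lengths tend to 0. We may therefore fix $j$ so that all copies project into $U$.

Every $(j+2)$-tile contains $(j+1)$-tiles of both labels with non-zero offsets. Choose a copy in such tiles, and apply Claim \ref{DEEP} and then (d). We obtain:
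\begin{itemize}
\item[($*$)] for all $(p,q)\in Z^{j+2}(u)\times Z^{j+2}(v)$, there is $c$ projecting into $U$ such that $c_{j+2}$ has line $w_0$ and heads $(p,q)$.
\end{itemize}

Now let an $l$-configuration have line $e_\omega$, $X$-offset 0 and $Y$-offset $\langle w,k,d\rangle$. By \eqref{EMBED}, the map $\pi_l$ executes $\omega$, appends the bits $(k,d)$ and sets the line to $w$. With line $w_0$, the same holds without any operation. So the $Y$-offsets at levels $j+2,j+3,\dots$ allow us to prescribe the appended bits at each stage, the operation at each stage after the first, and the final line.

After stage $j+2$, use $m$ stages to give the register the value that it has in $c'$, by means of \op{Zero}, \op{Inc} and \op{Idle}. The memory then has length $\ell=j+3+m$. A stage that executes \op{Key} deletes the first bit of the key and adds two arbitrary bits at its end. A stage that executes \op{Data} does the same to the data, provided that the key is zero. We continue as follows.
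\begin{itemize}
\item In $\ell$ stages that execute \op{Key}, make the key equal to $0^{2\ell}$.
\item In $2\ell$ stages that execute \op{Data} and append the key bit 0, make the data equal to any given word of length $4\ell$.
\item In $4\ell$ stages that execute \op{Key}, make the key equal to any given word of length $8\ell$, while appending any $4\ell$ bits to the data.
\end{itemize}
Let $n=8\ell$. Given $c'\in\cC_n$, we have found offsets at levels $j+2,\dots,n-1$ that produce the line, register and memory of $c'$, whatever the register and memory at level $j+2$. Starting from the heads of $c'$ and going down the levels, these offsets determine a pair $(p,q)$ of cuts of level $j+2$. The configuration $c$ given by ($*$) satisfies $c_n=c'$. \hfill$\Box$
\medskip

An orbit of $F$ need not cover its whole tree, since it may follow just one side of a bi-infinite path. The purpose of the lines $w_1$ and $w_2$ is to attach suitable finite trees to both sides of every long path.
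\medskip

\noindent{\sl Proof of Theorem \ref{MAIN} (ii).} Fix $U$, the level $n$ given by Lemma \ref{STEER}, and $(x,y)$. Write $c[r]$ for the configuration $c$ with its register replaced by $r$.

Let $c\in\cC_n$ have line $w_2$. Applying (b) $n$ times, we find $b\in\cC_0$ whose line carries \op{Zero} and such that, for every $r$, the $P$-orbit of $c[r]$ passes through $b[r]$ before it returns to $\cC_n$. All the $b[r]$ have the same image $z$ under $P$. The edges
\[
\{b[0],z\},\quad\{b[1],z\},\quad\{b[2],z\}
\]
have consecutive types. We call the middle one a {\em gate}.

We claim that for $r\in\{0,2\}$, the set $\Up(b[r])$ is finite, with size bounded independently of $c$. Consider a segment of $P$-orbit that ends at $b[r]$ and meets $\cC_n$, and let $c''$ be its last point in $\cC_n$. Then $P_nc''=P_n(c[r])$. Since only $w_2$ leads to the successor of $w_2$, we have $c''=c[r']$ for some $r'$. The orbit of $c''$ contains both $b[r']$ and $b[r]$, and it visits $z$ only once, so $r'=r$. But $c[r]$ has no preimage under $P_n$, because $w_2$ is only entered after \op{One}. Thus the segment meets $\cC_n$ only once. Since entrance times to $\cC_n$ are bounded, all segments ending at $b[r]$ have bounded length. Degrees are at most $J$, and the claim follows. Notice also that $\Up(b[r])$ contains $\Up(c[r])$, hence a configuration that projects into $U$.

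By (a), every $P$-orbit passes through a gate between two visits to $\cC_{n+1}$, and so within bounded time. Removing all gates from the forest therefore leaves only finite components. By Claim \ref{TOUR}, every forward orbit of $F$ is infinite, so it crosses gates at arbitrarily large times.

If it crosses a gate from $b[1]$ to $z$, then it next enters $\Up(b[2])$ and covers $\Z_J\times\Up(b[2])$. If it crosses a gate from $z$ to $b[1]$, then it has just covered $\Z_J\times\Up(b[0])$. When the crossing is late enough, it did so at positive times. In both cases, the projected forward orbit meets $\{i\}\times U$ for every $i\in\Z_J$. \hfill$\Box$

\section{Discussion}\label{S-DISC}
For interval exchanges, minimality without unique ergodicity requires special lengths. For rectangle exchanges, it can be forced by the combinatorics alone. In our family it holds for almost every parameter, for a residual set of parameters, and for all pairs of quadratic irrationals. The second head is essential: with one head, the contour map is an interval exchange of rank two, which is uniquely ergodic as soon as it is minimal \cite{B88}.

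The difference can be seen in the renormalisation. Rauzy induction keeps an interval exchange within a finite set of permutations, and the recurrence of this process yields unique ergodicity \cite{V82}. Here the slopes of $\mathcal R^nu$ and $\mathcal R^nv$ may well recur, but the induced automaton $P_n$ has $4^n\#\Sigma$ states. This growth is possible because the number of paths that can cross the side of a two-dimensional tile increases with its size.

The number $\nu$ produced by the proof is very large, and we have not tried to estimate it. Besides, the polytopes that make up $\cE_\nu$ have various dimensions, and our open set has dimension two. The result shows that no analogue of the Masur--Veech theorem holds for all combinatorial types. It leaves open which types do satisfy such a theorem, and in particular what happens for exchanges of few rectangles.

\appendix
\section{Proof of Lemma \ref{RIGID}}\label{A-RIGID}
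Let $Q=J\,\#\Sigma$. Cells have four {\em shapes}, according to whether their width is $\alpha$ or $1-\alpha$ and their height is $\beta$ or $1-\beta$, these lengths being regarded as formal expressions. The map $F_{\alpha,\beta}$ has $Q$ source cells of each shape. We fill the square $[0,Q+2)^2$ as follows.
\begin{itemize}
\item The $Q$ unit squares on which $F_{\alpha,\beta}$ acts are placed in $[2,Q+2)\times[2,3)$. They form the {\em core}.
\item The block $[0,2)\times[0,Q)$ is divided into four columns of widths $\alpha,1-\alpha,\alpha,1-\alpha$. From the bottom up, the first and third consist of $Q$ cells of height $\beta$ followed by $Q$ cells of height $1-\beta$. In the second and fourth, the order is reversed.
\item The block $[2,Q+2)\times[0,2)$ is divided into four rows in the same way, with the roles of the two coordinates exchanged.
\item Each remaining unit square is divided into four cells.
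\end{itemize}
The two middle columns contain $Q$ cells of each shape, and so do the two middle rows. Distribute all cells outside the core into chains, one for each source cell $R$ of the core. The chain of $R$ consists of cells with the shape of $R$, and includes one cell from the middle columns and one from the middle rows.

Let $T_{\alpha,\beta}$ send $R$ through its chain and then to $F_{\alpha,\beta}(R)$. This is an exchange of $\nu=4(Q+2)^2$ rectangles. All its coordinates are fixed integer combinations of $\alpha,1-\alpha$ or of $\beta,1-\beta$. After scaling by $1/(Q+2)$, we obtain an injective affine map into $\cE_\nu$.

Let $\alpha,\beta$ be irrational, and let $T'$ be an exchange close to $T_{\alpha,\beta}$, before scaling. If two rectangles of one of the partitions of $T_{\alpha,\beta}$ share a segment of positive length, then they still do for $T'$. Indeed, no other rectangle meets a small disc around the midpoint of this segment, so these two must fill it. Contacts with the boundary of the square persist for the same reason.

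Since $\beta$ and $1-\beta$ are rationally independent, the inner horizontal sides of adjacent columns are never aligned. Two consecutive cells of a middle column therefore have a common neighbour on the left and a common neighbour on the right. Hence, for $T'$, all cells of a middle column have the same width. A source cell, its chain and its target are congruent. So all rectangles that had width $\alpha$ now have a common width $a$, and all others have a common width $a'$. Likewise, there are only two heights $b$ and $b'$.

Follow a horizontal line that avoids all horizontal sides in a partition of $T_{\alpha,\beta}$. The contacts along it persist. So each abscissa of $T'$ is the same integer combination of $a,a'$ as it was of $\alpha,1-\alpha$, and this combination is unique because $\alpha$ is irrational. At the right side of the square, this gives $a+a'=1$. The same argument applies to ordinates. Hence $T'=T_{a,b}$. \hfill$\Box$

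\section{Proof of Lemma \ref{MARK}}\label{A-MARK}
Until the last step, $u$ is a Sturmian sequence on the letters $0,1$. We use the following standard fact, see \cite[Chapter 6]{PF02}. If a Sturmian sequence on the letters $a,b$ is cut before each $a$, then the tiles are $ab^j$ and $ab^{j+1}$ for some $j\geq0$, and they form a Sturmian sequence. The integer $j$ and the new subshift depend only on the original subshift. The symmetric statement holds when cutting after each $a$.
\medskip

\noindent{\sl Nested sets of cuts.} Let $\partial u$ be obtained by cutting $u$ before each 0 and labelling the tile $01^j$ by $j$ mod 2. Iterating $\partial$ gives sets of cuts $\Z=M_0\supset M_1\supset\cdots$ of $u$. Let $A_t$ and $B_t$ be the words of $u$ that correspond to the letters 0 and 1 of $\partial^tu$. Then
\[
\{A_{t+1},B_{t+1}\}=\{A_tB_t^{j_t},A_tB_t^{j_t+1}\},
\]
where $A_{t+1}$ has the even exponent. We call step $t$ {\em fast} if $j_t\geq1$, and {\em slow} otherwise.

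Let $E_t$ be the set of cuts of $M_t$ with a tile $B_t$ on their left and a tile $A_t$ on their right. Since $B_{t+1}$ ends with $B_t$, we have $E_{t+1}\subset E_t\subset M_{t+1}$. The tiles of $E_t$ form a Sturmian sequence, and they are
\begin{equation}\label{ETILES}
A_tB_t^{j_t},\ A_tB_t^{j_t+1}\ \text{ if step $t$ is fast},\qquad A_t^iB_t,\ A_t^{i+1}B_t\ \text{ if it is slow},
\end{equation}
for some $i\geq1$. In particular, each of them contains both $A_t$ and $B_t$. Let $t^+$ be the smallest integer larger than $t$ such that step $t^+-1$ is fast. In the slow case, $A_{t+l}=A_t$ and $B_{t+l}=A_t^lB_t$ for $l\leq i$, and $t^+=t+i+1$. Define $t_0=0$ and $t_{k+1}=t_k^+$.
\medskip

\noindent{\sl Lengths.} Let $\ell_t=|A_t|+|B_t|$ and $\mu_t=\min(|A_t|,|B_t|)$. We have
\begin{equation}\label{LEN}
\ell_{t+1}\geq\ell_t+|A_t|,\qquad\mu_{t+1}\geq\mu_t,\qquad\mu_{t+1}\geq\ell_t\ \text{ if step $t$ is fast}.
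\end{equation}
Hence $\ell_{t+d}\geq(2+d)\mu_t$. If $t\geq t_k$, then the first $k$ fast steps divide the other steps before $t$ into $k+1$ blocks, whose lengths $d_0,\dots,d_k\geq0$ add up to $t-k$. Consequently,
\begin{equation}\label{GAIN}
\ell_t\geq\prod_{i=0}^k(2+d_i)\geq2^k(t-k)\qquad\text{for}\ t\geq t_k.
\end{equation}
We shall test $E_s$ with $O(s)$ states, and $E_{t_k}$ with a number of states that depends only on $k$. For their intersection these costs add up, whereas the gains multiply by \eqref{GAIN}.
\medskip

\noindent{\sl A walk.} Define the sign and the height of a word by
\[
\epsilon(w)=(-1)^{\text{number of 1's in }w},\qquad h(0)=1,\quad h(1)=0,\quad h(ww')=h(w)+\epsilon(w)h(w').
\]
They describe a walker on $\Z$ who steps forward on reading 0 and turns around on reading 1. By induction, $\epsilon(A_t)=h(A_t)=1$ and $\epsilon(B_t)=-1$. The next claim is a finite-time, symbolic form of the renormalisation of strictly heavy points in \cite{R11}.
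\begin{Claim}\label{WALK}
Let $t\geq1$. A cut $p$ belongs to $M_t$ iff the heights $h(u_p\cdots u_{p+l-1})$, $l\geq1$, take the value $t$ before they take the value 0. In this case, the word read when $t$ is first reached is $A_{t-1}\cdots A_1A_0$.
\end{Claim}
\noindent{\sl Proof.} The claim is clear if $t=1$ or $u_p=1$. Let $u_p=0$, and number the walker's steps from $i=0$. Let $g_i$ be the lower of the two heights joined by step $i$, so that $g_0=0$. Steps $i$ and $i+1$ have the same direction iff the corresponding letter of $\partial u$ is 0. In this case $g_{i+1}-g_i$ equals this direction, and otherwise $g_{i+1}=g_i$. Hence $(g_i)$ is the walk defined by $\partial u$ from the cut $p$.

The original walk first returns to 0 at the first step $i\geq1$ with $g_i=0$. It first reaches $t+1$ at the first step $i$ with $g_i=t$, having then read $i$ tiles of $M_1$ and one more 0. Thus the claim for $\partial u$ and $t$ implies the claim for $u$ and $t+1$. \hfill$\Box$
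\medskip

\noindent{\sl A reader for $E_s$.} Let $s\geq1$ and $t\in\{s,s+1\}$. To test $M_t$, sweep to the right, storing the current height and sign, until a move leaves the height outside $\{1,\dots,t-1\}$. Record whether it equals $t$. Then sweep to the left, undoing the steps, until a move again leaves the height outside $\{1,\dots,t-1\}$. This happens exactly at the initial cut. By Claim \ref{WALK}, this reader tests $M_t$. It has $O(s)$ states.

Every cut of $E_s$ is followed by a word of height $t$, whose length is at most $|A_s|+\dots+|A_0|\leq2\ell_s$ by \eqref{LEN}. This word fits into two tiles of $E_s$, and crossing it in either direction changes the stored height by $\pm t$. Hence, from any state, each sweep stops within bounded $E_s$-distance.

To test $E_s$, first test $M_{s+1}$ and reject on failure. Then move left, testing $M_s$ after each move, until this test succeeds, and compute the sign of the word crossed. Return in the same way, and accept iff this sign is $-1$. This reader has at most $Cs$ states and is $C$-confined by $E_s$, where $C$ is an absolute constant.
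\medskip

\noindent{\sl A reader for $E_{t_k}$.} We show by induction that one reader, with $S_k$ states, tests $E_{t_k}$ and is $K_k$-confined by it, in every $u$. For $k=0$, it inspects the two adjacent letters.

Assume that such a reader is given for $t=t_k$. With its help, we can {\em hop} across one tile of $E_t$ in either direction, and compute the {\em kind} $(\epsilon,h\ \text{mod}\ 3)$ of this tile. The two tiles in \eqref{ETILES} are of different kinds. More precisely:
\begin{itemize}
\item If step $t$ is fast, they have opposite signs. A cut of $E_t$ belongs to $E_{t^+}$ iff the tile on its left has sign $-1$ and the tile on its right has sign $1$.
\item If step $t$ is slow, both have sign $-1$, and the height of the long tile exceeds that of the short one by 1. The short tile is $B_{t+i}$ and the long one is $A_{t+i}B_{t+i}$. So a cut belongs to $E_{t^+}$ iff it is the left end of a long tile, the maximal run of short tiles after this tile has odd length, and the maximal run before it has even length, possibly zero.
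\end{itemize}
At a cut $p$, the new reader rejects if $p\notin E_t$. Otherwise, it finds the kinds of the tile $V_0$ on the left and of the two tiles $V_1,V_2$ on the right, and returns to $p$. If $\epsilon(V_1)=1$, it accepts iff $\epsilon(V_0)=-1$. If $\epsilon(V_1)=-1$, it rejects unless
\[
\epsilon(V_2)=-1\quad\text{and}\quad h(V_1)\equiv h(V_2)+1\ \text{mod}\ 3.
\]
These conditions hold iff step $t$ is slow, $V_1$ is long and $V_2$ is short. In that case, the reader stores the kind of $V_2$. It finds the parity of each of the two runs adjacent to $V_1$ by hopping until it meets a tile of another kind. Each time, it comes back across the run until it meets a tile of another kind, which is $V_1$. So it can return to $p$ with the correct verdict.

From any state, the reader completes at most one interrupted test of $E_t$. It then performs a bounded number of single hops, and of sweeps that stop at the first tile whose kind differs from a stored one. By the description above, every tile of $E_{t^+}$ contains both tiles of $E_t$. Each sweep therefore stops within bounded $E_{t^+}$-distance, whatever the stored kind. This completes the induction.
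\medskip

\noindent{\sl Conclusion.} For $s>k\geq1$, let $t=\max(s,t_k)$ and
\[
Z(u)=E_t=E_s\cap E_{t_k}.
\]
Running the two readers in turn tests $Z(u)$.

For a sequence on two letters of $\{1,2,3\}$, let the smaller letter play the role of 0. The reader first inspects the two letters adjacent to $p$. Since $Z(u)\subset E_0$, it rejects unless the left one is larger. Otherwise it stores this pair of letters and runs the binary reader, with the instruction to halt if it meets the third letter.

Suppose that it is started in a state in which the stored pair is wrong. Then it halts on leaving the current run of equal letters, and such a run contains no whole tile. It cannot stay in this run forever. Indeed, every word $0^l$ or $1^l$ occurs in some Sturmian sequence, in which the binary reader halts from any state. We thus obtain, for an absolute constant $C'$,
\[
S\leq C'(s+S_k),\qquad K\leq C'+K_k.
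\]
By \eqref{GAIN}, all tiles have length at least $N=2^k(s-k)$. Choosing $k$ with $2^k>C'L$, and then $s$ large, gives $N\geq L(S+K)$.

Since a fast step has occurred, both $A_t$ and $B_t$ contain both letters. Together with \eqref{ETILES}, this gives (i). All substitutions above are unimodular, so the vectors that count the letters in the two tiles form a basis of $\Z^2$. The two letters form a basis of $(\Z/2\Z)^2$. Hence the sums of the two tiles are distinct and non-zero, which gives (ii). All these objects depend only on the subshift of $u$. \hfill$\Box$

\section{The program, and proof of Lemma \ref{PROG}}\label{A-PROG}
{\bf Subroutines} (for a head $H\in\{X,Y\}$)
\begin{itemize}
\item $\op{Test}(H)$: run the reader of Lemma \ref{MARK} with the head $H$.
\item $\op{Put}(H)$: if $\op{Test}(H)$ rejects, go to \op{Abort}. Then, as long as \op{Dec} answers 0, move $H$ forward.
\item $\op{Get}(H)$: execute \op{Zero}. Then, as long as $\op{Test}(H)$ rejects, move $H$ backward and execute \op{Inc}, going to \op{Abort} if it answers 1.
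\item $\op{Jump}(H)$, forward or backward: if $\op{Test}(H)$ rejects, go to \op{Abort}. Then move $H$ repeatedly in this direction, until $\op{Test}(H)$ accepts. Return the sum of the labels crossed.
\end{itemize}
{\bf Abort}
\begin{itemize}
\item[A1.] As long as $\op{Test}(X)$ rejects, move $X$ backward. Let $d$ be the parity of the number of these moves.
\item[A2.] As long as $\op{Test}(Y)$ rejects, move $Y$ backward. If $d=1$, move $Y$ forward once. Go to $w_0$.
\end{itemize}
{\bf Main loop}
\begin{enumerate}
\item Line $w_0$: \op{Idle}.
\item $\op{Put}(X)$; $\op{Get}(Y)$.
\item Execute $\op{Ask}_1,\dots,\op{Ask}_5$. Let $\omega$ be the operation with this number, or \op{Idle} if there is none.
\item If $\omega$ is a move of $Y$, let $a$ be the result of the corresponding $\op{Jump}(Y)$. Otherwise:
\begin{itemize}
\item $\op{Put}(Y)$; $\op{Get}(X)$;
\item if $\omega$ is a move of $X$, let $a$ be the result of the corresponding $\op{Jump}(X)$; if not, execute $\omega$ and let $a$ be its answer;
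\item $\op{Put}(X)$; $\op{Get}(Y)$.
\end{itemize}
\item $\op{Upd}_a$; $\op{Put}(Y)$.
\item Line $w_1$: \op{One}. Line $w_2$: \op{Zero}. Line $w_3$: \op{Idle}.
\item $\op{Get}(X)$; go to $w_0$.
\end{enumerate}
We add the lines $e_\omega$, to which no line leads. Every call is replaced by its own copy of the subroutine. The variables $\omega,a,d$ and the partial sums take boundedly many values, and they are stored by duplicating lines. Steps 1, 6 and 7 are not duplicated. We insert \op{Idle} lines where a line would be its own successor. The resulting program has $O(S)$ lines, with an absolute constant, and its text does not involve $m$.

Assume $m\leq N$. At level $n$, when called at their first lines, the subroutines act as follows.
\begin{itemize}
\item $\op{Test}(H)$ accepts iff $H$ has offset 0.
\item If $H$ has offset 0, then $\op{Put}(H)$ makes this offset equal to the initial value of the register, while $\op{Jump}(H)$ crosses one $(n+1)$-tile and returns its label. If not, both abort.
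\item If $H$ has offset less than $m$, then $\op{Get}(H)$ loads this offset into the register and brings $H$ to offset 0. If not, it aborts.
\end{itemize}

\noindent{\sl Proof of (a) and (b).} Start from an element of $\cC_{n+1}$ with register $r$, so that the offsets are $(0,g)$ with $g=\langle w,k,d\rangle$. After step 2, the offsets are $(r,0)$ and the register holds $g$. Step 3 finds $\omega=\omega(w,k,d)$.

If $\omega$ is a move of $Y$, then step 4 performs it across an $(n+1)$-tile. Otherwise, step 4 restores the register $r$ and the offsets $(0,g)$, performs $\omega$ (across an $(n+1)$-tile if it is a move), and exchanges these values again. In both cases it ends with the answer $a$ of line $w$, with register $g$ and with offsets $(r',0)$, where $r'$ is the new value of the simulated register.

Steps 5 to 7 then produce the register $r'$ and the offsets $(0,\langle\mathrm{next}(w,a),k',d'\rangle)$. By \eqref{EMBED}, this is the image of the initial configuration under $P_{n+1}$. The line $w_0$ is not visited in between, and step 6 is. This proves (a). The configuration required in (b) is the one at which step 4 executes $\omega=\op{Zero}$.
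\medskip

\noindent{\sl Proof of (c) and (d).} A complete run of \op{Abort} ends at line $w_0$ with offsets $(0,d)=(0,\langle w_0,1,d\rangle)$. If the line is $w_0$ and the $X$-offset is positive, then $\op{Put}(X)$ aborts without displacing the heads. This proves (d).

Now start from any line. An interrupted test halts within $Z^{n+1}$-distance $K$. Later tests stay within the same distance of their starting cuts and return to them. Apart from tests, every \op{Put}, \op{Get} or \op{Jump}, and each of A1 and A2, terminates after moving its head by a bounded $Z^{n+1}$-distance, even if it is entered in the middle. So $w_0$ is reached after boundedly many of them, and after at most one \op{Key} or \op{Data} operation. If the configuration is then not in $\cC_{n+1}$, step 2 aborts, and a complete run of \op{Abort} leads into $\cC_{n+1}$. This proves (c).
\medskip

\noindent{\sl Proof of (e).} If $c$ is inside A2, then $X$ does not move before $w_0$ is reached, and (d) applies. If $c$ is inside A1, then A2 is run completely, and $w_0$ is reached with $Y$-offset 0 or 1. Either the $X$-offset is then 0, and we are done, or (d) applies.

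In all other cases, choose a head $H$ that is not used by the current subroutine, if there is one. As long as its offset is at least $m$, the configuration is not in $\cC_{n+1}$. This offset does not change until the program enters \op{Abort} at its first line, or calls \op{Put}, \op{Get} or \op{Jump} on $H$. Each of these calls aborts. Hence $\cC_{n+1}$ is first reached at the end of a complete run of \op{Abort}. \hfill$\Box$

\end{document}
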